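\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,array}
\usepackage[margin=80pt]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{question}[subsubsection]{Question}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mU}{\mathbb{U}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
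\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\la}{\lambda}

\begin{document}
\title[Localisation of atypical modules]{Localisation of atypical modules over general linear and orthosymplectic Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a localisation theorem for $\gl(m|n)$ and $\osp(m|2n)$ which applies to atypical central characters, including the trivial one. It identifies modules that are integrable over one factor of the even subalgebra with $D$-modules on spaces of matrices. It follows that every atypical block of finite-dimensional $\osp(m|2n)$-modules is a category of equivariant perverse sheaves on isotropic matrices. We further show that this equivalence preserves all extension groups, and realise the Yoneda algebra of a block as a convolution algebra.
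\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathfrak s$ be a simple Lie algebra. As a step towards a representation theory of all classical Lie superalgebras, Cheng and Coulembier \cite{CC} investigate the semisimple extension $(\mathfrak s\otimes\wedge(\xi))\rtimes\mathfrak d$ of the Takiff superalgebra. They compute the extensions between its simple finite-dimensional modules and look for a natural realisation of the algebra which these extensions form. The relations of their Lie superalgebra are those of the Cartan calculus, so it acts on the de Rham complex of any $D$-module on a variety with an action of $\mathfrak s$. If $\mathfrak s=\mathfrak{sl}(n)$ and the variety is a space of matrices with $n$ rows, the action extends to $\gl(n|n)$. In this paper we turn this observation into a localisation theorem for the general linear and orthosymplectic Lie superalgebras.

For semisimple Lie algebras, the theorem of Beilinson and Bernstein \cite{BB} translates questions about characters, extensions and Harish-Chandra modules into geometry. Penkov \cite{Pe} extended it to flag supervarieties for generic weights. However, a flag supervariety cannot account for an atypical block. Its twisted $D$-modules are those of the underlying flag variety, which carries at most one simple equivariant object for each twist, whereas an atypical block contains infinitely many simple finite-dimensional modules.

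Geometry has therefore entered indirectly. Brundan and Stroppel \cite{BS} describe finite-dimensional $\gl(m|n)$-modules by limits of arc algebras, and these algebras also govern perverse sheaves on Grassmannians. Super duality \cite{CLW} relates highest weight modules to category $\mathcal O$ for Lie algebras of infinite rank. The finite-dimensional $\osp(m|2n)$-modules do not form a highest weight category in general; Ehrig and Stroppel \cite{ES} describe them by a subquotient of an arc algebra, see also \cite{HNS}. Braverman, Finkelberg and Travkin \cite{BFT} give a geometric model for a degeneration of $\osp(m|2n)$ in which the odd bracket vanishes.

Our main result is Theorem~\ref{ThmLoc}. Write $\fg_{\bar0}=\fg'\oplus\fg''$, and consider $\fg$-modules which are integrable over $\fg''$, with weights bounded by an integer $r$. No condition is imposed on the action of $\fg'$. Let $X$ be the space of $r$-tuples of vectors in the natural representation of $\fg'$. We construct an explicit exact functor to such $\fg$-modules from $D$-modules on $X$ which are monodromic for the upper triangular group in $GL_r$ and, in the orthosymplectic case, supported on isotropic tuples. Under a simple condition on the central character this functor is an equivalence. For every $\gl(m|n)$ and $\osp(m|2n)$, the trivial central character satisfies the condition for a suitable choice of $\fg''$. In particular, the corresponding Harish-Chandra modules become perverse sheaves. We do not treat modules which are integrable over neither factor.

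Our second result, Theorem~\ref{ThmFd}, concerns finite-dimensional modules. Every block of $\osp(m|2n)$ of atypicality $k>0$ is equivalent to a category of $Sp_{2k}$- or $SO_{2k}$-equivariant perverse sheaves on isotropic matrices with $2k$ rows. Moreover, its extension groups are the morphism spaces in the equivariant derived category. This solves the realisation problem of \cite{CC} for the orthosymplectic family: the Yoneda algebra is Morita equivalent to the equivariant Borel--Moore homology of a variety of Steinberg type.

The proofs combine Howe's dual pairs \cite{Ho} with the theory of Harish-Chandra bimodules of Bernstein and Gelfand \cite{BG}. Our functor is of the type used by Arakawa and Suzuki \cite{AS} and by Khoroshkin and Nazarov \cite{KN} to construct modules over Hecke algebras and Yangians. The key point is that it annihilates no $D$-module. This is a statement about `windows' of representations, in the spirit of \cite{SV}. We prove it by enlarging the Lie superalgebra and descending again, with the central character as the only obstruction.

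The paper is organised as follows. Section~\ref{SecPrel} introduces the dual pairs and the facts we need about highest weight modules. In Section~\ref{SecLevel} we present the algebra of invariant differential operators as a quotient of $U(\fg)$ by a single relation, and match central characters. Section~\ref{SecLoc} contains the localisation theorem, and Section~\ref{SecFd} the results on finite-dimensional modules and their extensions.

\section{Preliminaries}\label{SecPrel}

The ground field is $\mC$. Modules over superalgebras are $\mZ/2$-graded, morphisms are even, and $\Pi$ is the parity shift. We use \cite{CW,Mu} as general references on Lie superalgebras.

\subsection{Three dual pairs}

\subsubsection{} Let $W$ be a superspace with even part $V'$ of dimension $a>0$ and odd part $V''$ of dimension $b>0$, and set $s=a-b$. Fix $r\ge1$. We treat three cases in parallel.
\begin{center}
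\begin{tabular}{|c|c|c|c|c|c|}
\hline
Case & non-degenerate even form on $W$ & $\fg\subset\gl(W)$ & $G'$ & $G''$ & $K$\\
\hline\hline
A & none & $\gl(a|b)$ & $GL_a$ & $GL_b$ & $GL_r$\\\hline
C & supersymmetric & $\osp(a|b)$ & $SO_a$ & $Sp_b$ & $Sp_{2r}$\\\hline
D & skew-supersymmetric & $\osp(b|a)$ & $Sp_a$ & $SO_b$ & $O_{2r}$\\\hline
\end{tabular}
\end{center}
In Case D we assume $b\ge2$. We have $\fg_{\bar0}=\fg'\oplus\fg''$, where $\fg'$ and $\fg''$ are the Lie algebras of $G'$ and $G''$. We write $\fk$ for the Lie algebra of $K$, $K^\circ$ for its identity component and $\mU$ for its natural representation.

\subsubsection{Level} In Case A, let $h\in\fg''$ be a diagonal matrix unit and set $I_r=\{0,\dots,r\}$. In Cases C and D, choose isotropic vectors $v,v^*\in V''$ with $(v,v^*)=1$. Let $h\in\fg''$ act on them by $1$ and $-1$, and by zero on their orthogonal complement, and set $I_r=\{-r,\dots,r\}$. We say that a $\fg$-module has \emph{level $r$} if it is annihilated by
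$$f_r=\prod_{j\in I_r}(h-j).$$
The ideal generated by $f_r$ does not depend on the choice of $h$, by conjugacy. A module of level $r-1$ also has level $r$.

Since $U(\fg)$ is finite over $U(\fg_{\bar0})$, a finitely generated $\fg$-module which is integrable over $G''$ contains only finitely many $G''$-types. It therefore has level $r$ for large $r$, after a twist by a power of the Berezinian in Case A.

\subsubsection{Differential operators} Let $\cA=\cA_r$ be the superalgebra of polynomial differential operators in variables $x_{\alpha i}$, $1\le i\le r$, which form a basis of $W\otimes\mC^r$. We filter $\cA$ by placing the $x_{\alpha i}$ and the derivatives $\partial_{\alpha i}$ in degree one. These generators span $W\otimes\mU\oplus W^*\otimes\mU^*$ in Case A, and $W\otimes\mU$ in Cases C and D. Thus $K$ acts on $\cA$.

There are commuting homomorphisms $U(\fg)\to\cA\leftarrow U(\fk)$, see \cite{Ho}. The first is given by linear vector fields, and the second induces the differential of the $K$-action. In Case A the image of $\fk$ is spanned by the $e_{ij}=\sum_\alpha x_{\alpha i}\partial_{\alpha j}$. In Cases C and D it is spanned by
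$$e_{ij}=\sum_\alpha x_{\alpha i}\partial_{\alpha j}+\frac s2\delta_{ij},$$
the quadrics $(x_i,x_j)$ and the corresponding Laplacians. Let $\ft\subset\fk$ be spanned by the $e_{ii}$, so that $\ft^*=\mC^r$. Let $\fn\subset\fk$ be spanned by the $e_{ij}$ with $i<j$ and, in Cases C and D, the quadrics. We use the following constants.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Case & $\rho$ & $\mu^\circ$ & $c_r$\\
\hline\hline
A & $(-1/2,-3/2,\dots,1/2-r)$ & $0$ & $1/2-r$\\\hline
C & $(r,\dots,2,1)$ & $(-s/2,\dots,-s/2)$ & $r-s/2$\\\hline
D & $(r-1,\dots,1,0)$ & $(-s/2,\dots,-s/2)$ & $r-1-s/2$\\\hline
\end{tabular}
\end{center}
The entries of $\zeta^\circ:=\mu^\circ+\rho$ are $c_1,\dots,c_r$, in some order.

\subsubsection{}\label{SecSplit} Separating even and odd variables gives
$$\cA=D(X)\otimes\End(\mS),\qquad X=(V'\otimes\mC^r)^*,\qquad \mS=\wedge(V''\otimes\mC^r).$$
Hence $\cM\mapsto\cN=\cM\otimes\mS$ is an equivalence from $\mZ/2$-graded $D(X)$-modules to $\cA$-modules. The actions of $\fg'$ and $\fg''$ on $\cN$ come from the first and the second factor, while $\fk$ acts diagonally.

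We view points of $X$ as matrices with columns $x_1,\dots,x_r$. The group $B\subset GL_r$ of upper triangular matrices acts by rescaling columns and adding columns to later ones. In Cases C and D, let $X^{\iso}\subset X$ be the locus where the columns span an isotropic subspace. In Case A set $X^{\iso}=X$.

\subsection{Highest weight vectors}

\subsubsection{} Let $\tO$ be the category of $\fk$-modules on which $\fn$ acts locally nilpotently and $\ft$ locally finitely. Weight spaces are understood in the generalised sense. Fix $\mu\in\ft^*$ and set $\zeta=\mu+\rho$. We call $\mu$ \emph{dominant} if $\langle\zeta,\alpha^\vee\rangle\notin\mZ_{<0}$ for all positive roots $\alpha$, and \emph{regular} if $\langle\zeta,\alpha^\vee\rangle\ne0$ for all roots. For $N\in\tO$ we define
$$\Psi(N)=\Psi_\mu(N):=(N^{\fn})_\mu .$$
Let $Z$ be the centre of $U(\fk)$ and $\fm\subset Z$ the annihilator of the Verma module $\Delta(\mu)$. If $\mu$ is dominant, the summand of $N$ on which $\fm$ is locally nilpotent has no weights larger than $\mu$, and $\Psi(N)$ is its $\mu$-weight space. In that case $\Psi$ is exact.

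Let $\fm_\mu\subset S(\ft)$ be the maximal ideal of $\mu$. For $j\ge1$ we set
$$U_j=U(\fk)/U(\fk)\fm^j,\qquad \Delta_j=U(\fk)/(U(\fk)\fn+U(\fk)\fm_\mu^j).$$
If $j=1$ or $\mu$ is regular, the Harish-Chandra homomorphism identifies $Z/\fm^j$ with $S(\ft)/\fm_\mu^j$, and $\Delta_j$ is a $U_j$-module which is free over $Z/\fm^j$. The next two lemmas go back to \cite{BG}.

\begin{lemma}\label{LemBG}
Let $\mu$ be dominant, and assume that $j=1$ or that $\mu$ is regular. Let $Q$ be a $U(\fk)$-bimodule with $Q\fm^j=0$ whose adjoint action integrates to $K^\circ$. Then
$$Q^{K^\circ}\to\Psi(Q\otimes_{U_j}\Delta_j),\qquad y\mapsto y\otimes1,$$
is bijective, and $\Psi(\Tor_i^{U_j}(Q,\Delta_j))=0$ for $i>0$.
\end{lemma}
\begin{proof}
First take $Q=E\otimes U_j$ for a finite-dimensional $K^\circ$-module $E$. By Kostant's theorem, $Q^{K^\circ}$ is free over $Z/\fm^j$ of rank $\dim E_0$. Since $\Psi$ is exact, $\Psi(E\otimes\Delta_j)$ is free over $Z/\fm^j$ as well, with reduction $\Psi(E\otimes\Delta(\mu))$. The Verma flag of $E\otimes\Delta(\mu)$ shows that this reduction has dimension $\dim E_0$. Modulo $\fm$ our map is injective, because $U_1$ acts faithfully on $\Delta(\mu)$ by Duflo's theorem. So the map is bijective.

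A general $Q$ has a resolution by direct sums of such bimodules, and they are free as right $U_j$-modules. Both claims now follow from the exactness of $\Psi$ and of $(-)^{K^\circ}$.
\end{proof}

\begin{lemma}\label{LemTrans}
Let $\mu$ be dominant and regular, and let $0\ne N\in\tO$ have weights in $\mu+\mZ^r$. Then $\Psi(N\otimes E)\ne0$ for some finite-dimensional $K^\circ$-module $E$.
\end{lemma}
\begin{proof}
By exactness we may assume that $N$ is simple, of highest weight $\nu$. Choose $\mu'\in\mu+\mZ^r$ such that $\mu'-\mu$ and $\mu'-\nu$ are highest weights of $K^\circ$-modules. Then $\Delta(\nu)$ is a quotient of $E_1\otimes\Delta(\mu')$, where $E_1$ is simple with lowest weight $\nu-\mu'$. By the translation principle, $\Delta(\mu')$ is a summand of $E_2\otimes\Delta(\mu)$ for some $E_2$. Hence there is a non-zero morphism $\Delta(\mu)\to N\otimes E_1^*\otimes E_2^*$.
\end{proof}

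\section{Modules of bounded level}\label{SecLevel}

In this section we identify the $\fg$-modules of level $r$ with the modules over $\cA^K$, and compare the central characters of $\fg$ and $\fk$.

\subsection{A presentation of the invariants} The surjectivity in the following theorem is due to Howe \cite{Ho}. We allow $r=0$, in which case $\cA=\mC$.

\begin{theorem}\label{ThmPres}
The homomorphism $U(\fg)\to\cA$ induces an isomorphism $U(\fg)/(f_r)\cong\cA^K$.
\end{theorem}
\begin{proof}
The element $h$ acts diagonalisably on $\mS$ with eigenvalues in $I_r$. So the ideal $J=(f_r)$ is mapped to zero. As $K$ is reductive, it suffices to show that
\begin{equation}\label{eqgr}
S(\fg)\to(\gr\cA)^K
\end{equation}
is surjective with kernel contained in $\gr J$.

Identify $\fg$ with $W\otimes W^*$, $\wedge^2W$ or $S^2W$, in Cases A, C and D respectively. The adjoint action then extends to an action of $\tilde\fg=\gl(W)\oplus\gl(W)$ in Case A, and of $\tilde\fg=\gl(W)$ otherwise. The fundamental theorems of invariant theory for $K$, see \cite{GW}, state that \eqref{eqgr} is surjective and that its kernel is generated by its lowest homogeneous component $T\subset S^d(\fg)$. Explicitly,
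\begin{align*}
T&=\wedge^{r+1}W\otimes\wedge^{r+1}W^*,& d&=r+1 &&\text{in Case A},\\
T&=\wedge^{2r+2}W,& d&=r+1 &&\text{in Case C},\\
T&=S_{(2^{2r+1})}W,& d&=2r+1 &&\text{in Case D},
\end{align*}
where $S_\pi$ denotes a Schur functor. These are statements about polynomial functors, so they hold for superspaces too. By \cite{BR}, $T$ is a simple $\tilde\fg$-module.

In Cases A and D set $y=h$. In Case C let $y\in\fg''$ correspond to $v\wedge v$, so that $[h,y]=2y$. The image of $y$ in $\gr\cA$ is a sum of $d-1$ even elements of square zero. Thus $y^d\in T$. We also have $y^d\in\gr J$. In Cases A and D it is the symbol of $f_r$. In Case C, the element $y^{r+1}$ raises eigenvalues of $h$ by $2r+2$, so it vanishes in $U(\fg)/J$.

Let $\mathfrak p\subset\tilde\fg$ be the stabiliser of the line $\mC y$. We claim that $\tilde\fg=\fg+\mathfrak p$. In Case A we have $y=v\otimes v^*$ with $v^*(v)\neq0$, and $\fg$ maps onto $W/\mC v\oplus W^*/\mC v^*$. In Case C we have $\fg v=W$. In Case D the plane $W_1=\langle v,v^*\rangle$ is non-degenerate, so $\fg$ maps onto $\Hom(W_1,W/W_1)$. This proves the claim. By the PBW theorem,
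$$T=U(\tilde\fg)y^d=U(\fg)y^d\subset\gr J,$$
where the inclusion holds since $\gr J$ is stable under the adjoint action.
\end{proof}

\subsection{Central characters}

\subsubsection{} For $j\ge1$, let $p_j\in Z$ act on $\Delta(\mu)$ by $p_j(\zeta)=\sum_i\zeta_i^j$ in Case A, and by $p_j(\zeta)=\sum_i\zeta_i^{2j}$ in Cases C and D. These elements generate $Z^K$.

We use the analogous central elements $z_j\in U(\fg)$, see \cite{CW,Mu}, normalised to vanish on the trivial module. In Case A, $z_j$ acts on $S_\pi W$ by
$$\sum_{i\ge1}\left((\pi_i-i+\tfrac12)^j-(\tfrac12-i)^j\right).$$
In Cases C and D it acts on a Verma module by $\sum_i(t'_i)^{2j}-\sum_i(t''_i)^{2j}$ plus a constant. Here $t'_i$ and $t''_i$ are the coordinates of the $\rho$-shifted highest weight which belong to $V'$ and $V''$. By a \emph{central character} we mean a character of the algebra generated by the $z_j$. This is the usual notion, except that for $\osp(2m|2n)$ it does not separate a character from its twist by the outer automorphism.

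The following is a super version of the correspondence of infinitesimal characters in \cite{Pr}.

\begin{lemma}\label{LemCap}
For all $j\geq1$, we have $z_j=p_j-p_j(\zeta^\circ)$ in $\cA$.
\end{lemma}
\begin{proof}
In Case A this holds on the faithful module $S(W\otimes\mC^r)=\bigoplus_\pi S_\pi W\otimes S_\pi\mC^r$.

Consider Cases C and D. View a point of $W\otimes\mU$ as a map $y:\mU\to W$, with adjoint $y^*$. The symbols of $z_1$ and $p_1$ are $\frac12\mathrm{str}(yy^*)^2$ and $\frac12\mathrm{tr}(y^*y)^2$, which agree. So $z_1-p_1$ is an element of $\cA^K$ of degree at most two which commutes with $\fg$. Since $\fg$ has no centre, it is a scalar.

For a $\fg$-module $N$, let $u_{\fg}$ be the operator $\frac12(z_1-1\otimes z_1)$ on $W\otimes N$. We claim that
\begin{equation}\label{eqphi}
z_j-1\otimes z_j=\phi_j(u_{\fg}),\qquad\text{where }\ \phi_j(u)=(u+\tfrac12)^{2j}-(u-\tfrac12)^{2j}.
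\end{equation}
This is an identity in $\End(W)\otimes U(\fg)$, so it suffices to check it when $N$ is a generic Verma module. Then $W\otimes N$ is a direct sum of Verma modules. On the summand where $t'_i$ is replaced by $t'_i\pm1$, we have $u_\fg=\pm t'_i+\frac12$, and \eqref{eqphi} is clear. For $t''_i$ both $u_\fg$ and the left-hand side change sign, and $\phi_j$ is odd. On a summand belonging to a zero weight of $W$, both sides vanish. The same identity holds for $\fk$, $\mU$ and $p_j$, with an operator $u_\fk$.

Now take $N=\cA$. The multiplication $m:W\otimes\mU\otimes N\to N$ is $\fg\oplus\fk$-linear. As $z_1-p_1$ is a scalar, we have $m\circ u_\fg=m\circ u_\fk$. The operators $u_\fg$ and $u_\fk$ commute, so $m\circ\phi_j(u_\fg)=m\circ\phi_j(u_\fk)$. By \eqref{eqphi}, this says that $z_j-p_j$ commutes with the generators of $\cA$. Hence it is a scalar.

To find the scalar, take a non-zero vector $\delta$ in an $\cA$-module which is annihilated by all $x_{\alpha i}$. It is $\fg$-invariant and $\fn$-invariant, and has weight $\mu^\circ$.
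\end{proof}

\subsubsection{} Let $\cC^r_\zeta$ be the category of $\fg$-modules of level $r$ on which all $z_j-p_j(\zeta)+p_j(\zeta^\circ)$ act locally nilpotently. In particular, $\zeta=\zeta^\circ$ corresponds to the trivial central character. By Theorem~\ref{ThmPres} and Lemma~\ref{LemCap}, $\cC^r_\zeta$ is the category of $\cA^K$-modules on which $\fm\cap Z^K$ is locally nilpotent. Every simple module of level $r$ lies in some $\cC^r_\zeta$.

\begin{corollary}\label{CorEdge}
Let $0\ne Y\in\cC^r_\zeta$.
\begin{enumerate}
\item If $Y$ has level $r-1$, then $c_r$ is an entry of $\zeta$, up to sign in Cases C and D.
\item In Case A, if $0$ is not an eigenvalue of $h$ on $Y$, then $-s-\frac12$ is an entry of $\zeta$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take a common eigenvector of the $z_j$ in $Y$. Applying Theorem~\ref{ThmPres} and Lemma~\ref{LemCap} for both $r$ and $r-1$, we find $\zeta'\in\mC^{r-1}$ with
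$$p_j(\zeta)-p_j(c_1,\dots,c_r)=p_j(\zeta')-p_j(c_1,\dots,c_{r-1})\qquad\text{for all }j.$$
So $\zeta$ and $(\zeta',c_r)$ have the same power sums, which proves (1).

For (2), use the Fourier automorphism of $\cA$, given by $x\mapsto\partial$ and $\partial\mapsto\mp x$. It preserves $\cA^K$, and sends $h$ to $r-h$ and $e_{ij}$ to $-e_{ji}-s\delta_{ij}$. Twisting $Y$ by it gives a module of level $r-1$ and replaces the entries $\zeta_i$ by $-\zeta_i-s-r$. Now apply (1).
\end{proof}

\section{Localisation}\label{SecLoc}

\subsection{The equivalence}

\subsubsection{} Let $\cD_\mu$ be the category of $\cA$-modules which belong to $\tO$ and have weights in $\mu+\mZ^r$. Under the equivalence in \ref{SecSplit}, it consists of the $\mZ/2$-graded $D(X)$-modules which satisfy the following conditions.
\begin{itemize}
\item They are supported on $X^{\iso}$.
\item They are equivariant for the unipotent radical of $B$.
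\item The Euler vector field of the $i$th column acts locally finitely, with eigenvalues in $\mu_i-\mu_i^\circ+\mZ$.
\end{itemize}
For $\cN\in\cD_\mu$, the space $\Psi(\cN)$ is stable under $\fg$ and belongs to $\cC^r_\zeta$. We say that $\zeta$ \emph{lies in the window} if
\begin{itemize}
\item in Case A, no entry of $\zeta$ is in $c_r-\mZ_{>0}$ or in $-s-\frac12+\mZ_{>0}$;
\item in Cases C and D, no entry of $\zeta$ or $-\zeta$ is in $c_r+\mZ_{>0}$.
\end{itemize}

\begin{theorem}\label{ThmLoc}
Let $\mu$ be dominant. In Case D, assume that no entry of $\zeta=\mu+\rho$ is zero. Then the exact functor
$$\Psi:\cD_\mu\to\cC^r_\zeta,\qquad \cM\otimes\mS\mapsto(\cM\otimes\mS)^{\fn}_\mu,$$
has the following properties.
\begin{enumerate}
\item It induces a bijection between the simple objects of $\cD_\mu$ which it does not annihilate and the simple objects of $\cC_\zeta^r$.
\item If $\mu$ is regular, it induces an equivalence $\cD_\mu/\ker\Psi\to\cC^r_\zeta$.
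\item If $\mu$ is regular and $\zeta$ lies in the window, it is an equivalence.
\end{enumerate}
\end{theorem}

Before the proof, we spell out the most atypical case.

\begin{corollary}\label{CorTriv}
Assume that $s\le0$ in Case A, $s\le1$ in Case C, and $s\le-1$ in Case D. Then the category of $\fg$-modules of level $r$ with generalised trivial central character is equivalent to the category of $\mZ/2$-graded $D(X)$-modules which are supported on $X^{\iso}$ and $B$-monodromic with unipotent monodromy.
\end{corollary}

Indeed, the entries of $\zeta^\circ$ are $c_1,\dots,c_r$. Under these assumptions $\mu^\circ$ satisfies all conditions of the theorem. For $\osp(m|2n)$, Case C applies when $m\le2n+1$, and Case D when $m\ge2n+1$.

\begin{example}
Take Case A with $a=b=n$. Then $\cM\otimes\mS$ is the de Rham complex of $\cM$. Consider the Takiff extension inside $\gl(n|n)$, realised as in \cite{CC}. Its subalgebra $\mathfrak{sl}(n)$ acts by Lie derivatives, $\mathfrak{sl}(n)\otimes\xi$ acts by contractions, and $\partial_\xi$ acts by the de Rham differential. Corollary~\ref{CorTriv} says that $\cM$ can be recovered from the $\gl(n|n)$-module of its $\fn$-invariant forms of weight zero.

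For $n=r=1$ we get $\Psi(\cM\otimes\mS)=\cM_0\oplus\cM_{-1}dx$, where $\cM_i$ is the generalised $i$-eigenspace of $x\partial$. The odd generators of $\gl(1|1)$ act by $x$ and $\partial$. This is the familiar description of monodromic $D$-modules on a line by nearby and vanishing cycles.
\end{example}

\subsection{Proof of the equivalence} We keep the assumptions of Theorem~\ref{ThmLoc} and set $R=\cA^{K^\circ}$. The image of $Z$ in $\cA$ is central in $R$.

\begin{lemma}\label{LemR}
Restriction to $\cA^K$ identifies the $R$-modules on which $\fm$ is locally nilpotent with the objects of $\cC^r_\zeta$.
\end{lemma}
\begin{proof}
Only Case D needs an argument. There $Z=Z^K\oplus Z^K\mathrm{Pf}$, where the Pfaffian $\mathrm{Pf}$ transforms under $K$ by the determinant and acts on $\Delta(\mu)$ by a non-zero multiple of $\prod_i\zeta_i$. Set $\fm_+=\fm\cap Z^K$. By our assumption on $\zeta$, the element $\mathrm{Pf}^2$ is invertible modulo $\fm_+^j$. Multiplication by $\mathrm{Pf}$ therefore exchanges the two $K$-isotypic parts of $R/R\fm_+^j$ bijectively, so that
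$$R/R\fm_+^j\cong(\cA^K/\cA^K\fm_+^j)\otimes_{Z^K}Z.$$
Since $Z$ is \'etale over $Z^K$ at $\fm$, we obtain $R/R\fm^j\cong\cA^K/\cA^K\fm_+^j$ for all $j$.
\end{proof}

\begin{prop}\label{PropFaith}
If $\mu$ is regular and $\zeta$ lies in the window, then $\Psi(\cN)\ne0$ for every non-zero $\cN\in\cD_\mu$.
\end{prop}
\begin{proof}
We begin with Cases C and D. Adding a hyperbolic plane to $V''$ replaces $s$ by $s-2$, and replaces the $\fk$-module $\cN$ by $\cN\otimes\wedge\mU$. If we choose $h$ in the new plane, it acts on $\cN\otimes\wedge^l\mU$ by $l-r$. Hence
$$Y_i=\Psi(\cN\otimes(\wedge\mU)^{\otimes i})$$
is a module of level $r$ over the Lie superalgebra obtained by adding $i$ planes. For that superalgebra the constant $c_r$ is replaced by $c_r+i$. For $i>0$, the eigenspaces of $h$ on $Y_i$ for the eigenvalues $r$ and $-r$ are both isomorphic to $Y_{i-1}$.

Every finite-dimensional $K^\circ$-module embeds in $(\wedge\mU)^{\otimes i}$ for large $i$. So some $Y_i$ is non-zero, by Lemma~\ref{LemTrans}. Take $i$ minimal. If $i>0$, then $Y_i$ has level $r-1$. By Corollary~\ref{CorEdge}(1), $c_r+i$ is an entry of $\zeta$ up to sign. This contradicts the window condition, so $Y_0\neq0$.

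In Case A, adding one dimension to $V''$ replaces $\cN$ by $\cN\otimes\wedge\mU$, and the new $h$ acts on $\cN\otimes\wedge^l\mU$ by $l$. Since $\wedge\mU\cong\wedge\mU^*\otimes\det$, the space
$$Y_{i,j}=\Psi_\mu(\cN\otimes(\wedge\mU)^{\otimes i}\otimes(\wedge\mU^*)^{\otimes j})\cong\Psi_{\mu+(j,\dots,j)}(\cN\otimes(\wedge\mU)^{\otimes(i+j)})$$
is a $\gl(a|b+i+j)$-module of level $r$. Its parameter is $\zeta+(j,\dots,j)$. By Lemma~\ref{LemTrans} some $Y_{i,j}$ is non-zero. Take $i+j$ minimal.

If $j>0$, the $r$-eigenspace of $h$ on $Y_{i,j}$ is $Y_{i,j-1}=0$. By Corollary~\ref{CorEdge}(1), $c_r-j$ is an entry of $\zeta$. If $j=0<i$, the $0$-eigenspace is $Y_{i-1,0}=0$. By Corollary~\ref{CorEdge}(2), $-s-\frac12+i$ is an entry of $\zeta$. Both are excluded, so $Y_{0,0}\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmLoc}]
Assume that $j=1$ or that $\mu$ is regular, and set
$$P_j=\cA\otimes_{U(\fk)}\Delta_j.$$
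As a $\fk$-module, $P_j$ is a quotient of the tensor product of the adjoint module $\cA$ with $\Delta_j$. So $P_j\in\cD_\mu$. It represents the functor which sends $\cN$ to the subspace of $\Psi(\cN)$ annihilated by $\fm_\mu^j$. Lemma~\ref{LemBG}, applied to $Q=\cA/\cA\fm^j$, gives
\begin{equation}\label{eqP}
\Psi(P_j)=R/R\fm^j.
\end{equation}

In a simple object of $\cD_\mu$ the eigenvectors of $\ft$ span a non-zero submodule, so $\ft$ acts semisimply. Among the objects with semisimple $\ft$-action, $P_1$ is finitely generated and projective, and it represents $\Psi$. By \eqref{eqP} its endomorphism algebra is opposite to $R/R\fm$. Hence $\Psi$ matches the simple quotients of $P_1$, and their parity shifts, with the simple $R/R\fm$-modules. Together with Lemma~\ref{LemR}, this proves (1).

Now let $\mu$ be regular. Then $\fm^j$ and $\fm_\mu^j$ annihilate the same vectors of $\Psi(\cN)$. So $\Psi$ has a left adjoint $\Phi$, given by
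$$\Phi(Y)=P_j\otimes_RY\qquad\text{if }\fm^jY=0,$$
and extended to all $Y$ by direct limits. The functors $\Psi$ and $\Phi$ are right exact and commute with direct limits. By \eqref{eqP}, the unit $Y\to\Psi\Phi(Y)$ is therefore always an isomorphism. An exact functor with a fully faithful adjoint is a Serre quotient functor, which proves (2). Part (3) follows from (2) and Proposition~\ref{PropFaith}.
\end{proof}

\subsection{Harish-Chandra modules}

\subsubsection{}\label{SecOrb} We call $i$ a \emph{pivot} of $x\in X^{\iso}$ if $x_i$ is not in the span of $x_1,\dots,x_{i-1}$. For $\la\subset\{1,\dots,r\}$, let $X_\la$ be the set of $x\in X^{\iso}$ whose pivots are the numbers $r+1-p$ with $p\in\la$. Set $t=|\la|$. Let $\Fl_t$ be the variety of flags $F_1\subset\dots\subset F_t$ with $\dim F_u=u$, which are required to be isotropic in Cases C and D. Taking the spans of the columns gives a map $X_\la\to\Fl_t$. Its fibres are $B$-orbits with connected stabilisers.

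Let $H\subset G'$ be a closed subgroup with finitely many orbits on the flag variety of $G'$. Then $B\times H$ has finitely many orbits on $X^{\iso}$. Let $\cP_r(H)$ be the category of $H$-equivariant perverse sheaves on $X^{\iso}$ whose simple constituents are $B$-equivariant.

\begin{corollary}\label{CorHC}
Under the assumptions of Corollary~\ref{CorTriv}, the category of $(\fg,H)$-modules of finite length, of level $r$ and with generalised trivial central character is equivalent to $\cP_r(H)\oplus\Pi\cP_r(H)$. Up to parity, its simple objects are classified by the triples consisting of a subset $\la\subset\{1,\dots,r\}$, an $H$-orbit in $\Fl_{|\la|}$, and an irreducible $H$-equivariant local system on that orbit.
\end{corollary}
\begin{proof}
The group $H$ acts on $\cA$, commuting with $K$, and its Lie algebra maps to $R$. Hence both $\Psi$ and $\Phi$ preserve $H$-equivariant structures. A simple $H$-equivariant object of $\cD_{\mu^\circ}$ is $\ft$-semisimple, so the underlying $D$-module is $B\times H$-equivariant. As there are finitely many orbits, it is regular holonomic. Conversely, the conditions which define $\cD_{\mu^\circ}$ are stable under extensions. It remains to apply the Riemann--Hilbert correspondence, see \cite{HTT}.
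\end{proof}

If $H$ is a symmetric subgroup, these are the Harish-Chandra modules of a real form in which $G''$ is compact. Examples are the superconformal algebras $\mathfrak u(2,2|4)$ and $\osp(8|4,\mathbb R)$. If $H$ is a Borel subgroup, we obtain a parabolic category $\mathcal O$.

\section{Finite-dimensional modules and higher extensions}\label{SecFd}

By \cite[Theorem~2]{GS}, every block of finite-dimensional $\osp(m|2n)$-modules of atypicality $k>0$ is equivalent to the principal block $\cF$ of
$$\fg=\osp(2k+e|2k),\qquad\text{for some }e\in\{0,1,2\}.$$
We therefore fix such a $\fg$. We use Case C if $e=0$ and Case D otherwise, always with $\mu=\mu^\circ$. Thus $a=2k$, and $G'=SO_{2k}$ if $e=0$, while $G'=Sp_{2k}$ if $e\in\{1,2\}$. The finite-dimensional $\fg_{\bar0}$-semisimple modules with generalised trivial central character form the category $\cF\oplus\Pi\cF$. From now on we ignore $\Pi$.

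\subsection{Blocks as categories of perverse sheaves}

\subsubsection{}\label{SecLab} We recall the simple modules in $\cF$, see \cite{GS} and \cite[\S2.1]{CW}. They are labelled by the sets $\la=\{\la_1>\dots>\la_t\}$ of at most $k$ positive integers. If $e=0$ and $t=k$, the set labels two modules, and we add a sign to the label. The hook partition of $L(\la)$, with rows read along $V''$, has Frobenius coordinates $(\la_u-1\,|\,\la_u-1)$ if $e=1$, and $(\la_u-1\,|\,\la_u)$ otherwise.

We only need the following consequence. For a Borel subalgebra in which the coordinates of $V''$ come first, the highest weight of $L(\la)$ begins with
\begin{equation}\label{eqhw}
\la_1,\ \la_2+1,\ \dots,\ \la_t+t-1.
\end{equation}
In particular, $L(\la)$ has level $r$ if and only if $\la\subset\{1,\dots,r\}$.

By \ref{SecOrb}, the $B\times G'$-orbits in $X^{\iso}$ have the same labels. They are the $X_\la$ with $|\la|\le k$, except that $X_\la$ has two components if $e=0$ and $|\la|=k$. All stabilisers are connected. So the simple objects of $\cP_r(G')$ are the intersection cohomology complexes $\IC_\la$ of the orbits.

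Inserting a zero first column embeds the space of matrices with $r$ columns into that with $r+1$ columns, and preserves the labels. Let $\cP$ be the union of the categories $\cP_r(G')$ under direct image. We write $\Hom^i_{G'}$ for morphisms of degree $i$ in the $G'$-equivariant derived category. These spaces do not depend on $r$, since the embeddings are closed.

\begin{theorem}\label{ThmFd}
\begin{enumerate}
\item The functors $\Psi$ yield an equivalence $\cP\to\cF$.
\item It sends $\IC_\la$ to $L(\la)$, for a suitable matching of the signs when $e=0$.
\item If $\cM,\cM'\in\cP$ correspond to $Y,Y'\in\cF$, then for all $i$ we have isomorphisms, compatible with composition,
$$\Ext^i_{\cF}(Y,Y')\cong\Hom^i_{G'}(\cM,\cM').$$
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) shows that the principal blocks for $e=1$ and $e=2$ are equivalent, in agreement with the expectation in \cite{ES}. For $e=1$, Corollary~\ref{CorHC} also applies in Case C. Hence the categories of perverse sheaves on isotropic matrices for $Sp_{2k}$ and for $SO_{2k+1}$ are equivalent.
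\end{remark}

Let $\cF^r\subset\cF$ be the subcategory of modules of level $r$. We prepare the proof with a bound on weights.

\begin{lemma}\label{LemBound}
Let $\cM$ be the $D$-module corresponding to $\IC_\la$. Set $t=|\la|$ and $\la_{t+1}=0$. If $\omega$ is a weight of $\fg''$ in $\Psi(\cM\otimes\mS)$, then
$$\omega_1+\dots+\omega_l\le\sum_{u=1}^l(\la_u+u-1)\qquad\text{for }l\le\min(t+1,k).$$
\end{lemma}
\begin{proof}
Write a non-zero vector of weight $\omega$ as $\sum_\theta m_\theta\otimes\theta$, where $\theta$ runs over monomials in $\mS$ of $\fg''$-weight $\omega$. Choose $\theta$ of minimal $\ft$-weight with $m_\theta\ne0$. Then $m_\theta$ is an $\fn$-invariant weight vector, and in particular a $B$-eigenvector.

Since $\cM$ is simple, $m_\theta$ is non-zero away from the boundary of $X_\la$. There, $\cM$ is filtered by the order of normal derivatives, with quotients $S^p(\mathsf N)\otimes\det\mathsf N$, where $\mathsf N$ is the normal bundle of $X_\la$. The leading term of $m_\theta$ is a non-zero $B$-eigensection of such a bundle. By column operations, it is non-zero at a point whose non-pivot columns vanish.

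Let $j(i)$ be the number of pivots which are at most $i$. If $i$ is not a pivot, then rescaling the $i$th column fixes this point. It acts with weight one on $a-j(i)$ normal directions and trivially on the others. So $m_\theta$ has degree at most $j(i)-a$ in the $i$th column. Having weight $\mu^\circ$ means that $m_\theta\otimes\theta$ has total degree $b-a$ in each column. Hence $\theta$ contains at least $b-j(i)$ of the $b$ odd variables of column $i$.

The product of all odd variables in a column has $\fg''$-weight zero. A non-pivot column $i$ therefore contributes at most $\min(l,j(i))$ to $\omega_1+\dots+\omega_l$. A pivot column contributes at most $l$. The total is at most
$$\sum_{u=1}^l\big(t+\#\{i\text{ non-pivot}\mid j(i)\ge u\}\big).$$
For $u\le t$ there are $(\la_u-1)-(t-u)$ non-pivots after the $u$th pivot, and for $u=t+1$ the set is empty. This gives the stated bound.
\end{proof}

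\begin{prop}\label{PropExt}
Let $\cE$ be the abelian category of all $G'$-equivariant $\cA$-modules. The functor $\Phi:\cF^r\to\cE$ induces isomorphisms on all extension groups.
\end{prop}
\begin{proof}
For a finite-dimensional $G'$-module $E$, the module $\cA\otimes_{U(\fg')}E$ is projective in $\cE$ and represents $\Hom_{G'}(E,-)$. It carries a commuting right action of $U(\fk)$.

The image of $U(\fg'')$ in $\cA$ lies in $\End(\mS)$. By Theorem~\ref{ThmPres} and the PBW theorem, $\cA^K\otimes_{U(\fg')}E$ is thus finite-dimensional. Hence an ideal of finite codimension in $Z$ annihilates $1\otimes E$ from the right, and so annihilates all of $\cA\otimes_{U(\fg')}E$. Let $Q$ be the summand of this module which belongs to $\fm$. It is projective in $\cE$, and $Q\fm^j=0$ for some $j$.

Set $P=Q\otimes_{U_j}\Delta_j$. By Lemma~\ref{LemBG}, $\Psi(P)=Q^{K^\circ}$ is finite-dimensional, so $P$ lies in $\Phi(\cF^r)$. For $\cN\in\Phi(\cF^r)$ we have
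$$\Hom_{\cE}(P,\cN)=\Hom_{G'}(E,\Psi(\cN)).$$
So the objects $P$ are projective generators of $\Phi(\cF^r)$. It suffices to show that $\Ext^i_{\cE}(P,\cN)=0$ for $i>0$.

The $\cA$-modules $\Tor_i^{U_j}(Q,\Delta_j)$ lie in $\cD_\mu$, as one sees from the resolution in the proof of Lemma~\ref{LemBG}. For $i>0$ they are annihilated by $\Psi$, so they vanish by Proposition~\ref{PropFaith}. Tensoring $Q$ with a free $U_j$-resolution of $\Delta_j$ therefore gives a projective resolution of $P$ in $\cE$. Consequently,
$$\Ext^i_{\cE}(P,\cN)=\Ext^i_{U_j}(\Delta_j,N),\qquad\text{where } N=\Hom_{\cE}(Q,\cN)\in\tO.$$

Both $U(\fk)$ and $U(\fk)/U(\fk)\fn$ are free over $Z$. So $U_j\otimes\wedge^\bullet\fn$ is a free resolution of $U_j/U_j\fn$. The module $\Delta_j$ is the summand of $U_j/U_j\fn$ of weight $\mu$ for the right action of $\ft$. Hence $\Ext^i_{U_j}(\Delta_j,N)=H^i(\fn,N)_\mu$. For $i>0$, a cochain of weight $\mu$ takes values in weights of $N$ larger than $\mu$. There are none, since $\fm^jN=0$ and $\mu$ is dominant.
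\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFd}]
Corollary~\ref{CorHC} for $H=G'$ gives equivalences $\cP_r(G')\to\cF^r$, and $\cF$ is the union of the $\cF^r$. We check that these equivalences are compatible. The direct image sends an $\cA_r$-module $\cN$ to the $\cA_{r+1}$-module $\cA_1\delta\otimes\cN$, where $\delta$ is annihilated by the variables of the new first column. The $(-s/2)$-eigenspace of $e_{11}$ in this module is $\delta\otimes\cN$, and it is annihilated by all $e_{1i}$ with $i>1$ and all $(x_1,x_i)$. Since $\delta$ is $\fg$-invariant, we get $\Psi(\cA_1\delta\otimes\cN)=\Psi(\cN)$. This proves (1).

Suppose that $\IC_\la$ is sent to $L(\kappa)$. Write $\la$ and $\kappa$ as decreasing sequences padded by zeros. By \eqref{eqhw} and Lemma~\ref{LemBound}, we have $\kappa\le\la$ in the lexicographic order. For fixed $r$, the functor induces a bijection between the two finite sets of simple objects, and each subset of $\{1,\dots,r\}$ labels equally many objects on both sides. By induction along the order, $\kappa=\la$. This proves (2).

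Finally we prove (3). Fix $i$. The category $\cF$ has enough projective objects. For large $r$, the module $Y'$ and the first $i+2$ terms of a projective resolution of $Y$ have level $r$. Then $\Ext^i_{\cF}(Y,Y')=\Ext^i_{\cF^r}(Y,Y')$. By Proposition~\ref{PropExt}, this group can be computed in the abelian category of $G'$-equivariant $D(X)$-modules.

The components of the moment map $T^*X=V'\otimes\mU\to\fg'$ are the pairings between $a$ vectors in $\mU$. For $r\ge a$ their zero locus has the expected dimension, as one sees by stratifying isotropic $a$-tuples by rank. So they form a regular sequence, and $D(X)$ is free over $U(\fg')$. Under this condition, the extension groups of equivariant $D(X)$-modules coincide with the morphism spaces in the equivariant derived category, by the theorem of Bernstein and Lunts \cite{BL}. The Riemann--Hilbert correspondence completes the proof.
\end{proof}

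\subsection{The Yoneda algebra}

\subsubsection{} For a label $\la$ with $|\la|=t$, let $j(i)$ be the number of its pivots which are at most $i$, and set $F_0=0$. We define
$$\widetilde X_\la=\{(F,x)\in\Fl_t\times X\mid x_i\in F_{j(i)}\text{ for all }i\}.$$
If $\la$ carries a sign, we use the corresponding component of $\Fl_t$. Then $\widetilde X_\la$ is a vector bundle over a flag variety, and $\pi_\la:\widetilde X_\la\to\overline{X_\la}$ is a resolution of singularities.

For $x\in X_\nu$, we introduce the local intersection cohomology polynomial
$$d_{\nu\la}(q)=\sum_i\dim\mathcal H^{-i-\dim X_\nu}(\IC_\la)_x\,q^i.$$
Set $l=k-|\nu|$. We let $g_\nu(q)$ be the Poincar\'e series of $BSp_{2l}$ if $e>0$, and of $BSO_{2l}$ if $e=0$. So $g_\nu(q)=\prod_{i=1}^l(1-q^{4i})^{-1}$, multiplied by $1+q^{2l}$ when $e=0$ and $l>0$.

\begin{corollary}\label{CorYon}
\begin{enumerate}
\item The Yoneda algebra $\bigoplus_{\la,\kappa}\Ext^\bullet_{\cF}(L(\la),L(\kappa))$ is Morita equivalent to the convolution algebra
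$$\bigoplus_{\la,\kappa}H^{G'}_\bullet(\widetilde X_\la\times_X\widetilde X_\kappa)$$
of equivariant Borel--Moore homology.
\item For all labels $\la$ and $\kappa$, we have
$$\sum_{i\ge0}\dim\Ext^i_{\cF}(L(\la),L(\kappa))\,q^i\;=\;\sum_\nu d_{\nu\la}(q)\,d_{\nu\kappa}(q)\,g_\nu(q),$$
where the sum runs over the finitely many orbits $X_\nu$ in $\overline{X_\la}\cap\overline{X_\kappa}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By the decomposition theorem, $\pi_{\la*}\mC$ is a direct sum of shifts of the $\IC_\nu$, and $\IC_\la$ occurs. The convolution algebra is the graded endomorphism algebra of $\bigoplus_\la\pi_{\la*}\mC$, see \cite[\S8.6]{CG}. So (1) follows from Theorem~\ref{ThmFd}.

A fibre of $\pi_\la$ consists of the flags whose members contain given nested isotropic subspaces. It is stable under a Borel subgroup of $G'$, so it is a union of Schubert cells. Hence the stalks of $\IC_\la$ are concentrated in degrees of one parity, and by self-duality so are its costalks.

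Taking the pivot columns makes $X_\nu$ a vector bundle over a $G'$-orbit of isotropic frames. The stabiliser of such a frame is connected, with reductive quotient $Sp_{2l}$ or $SO_{2l}$. So $H^\bullet_{G'}(X_\nu)$ is even, with Poincar\'e series $g_\nu$. The long exact sequences of the stratification therefore break up, see \cite[Proposition~2.6]{JMW}, and
$$\Hom^\bullet_{G'}(\IC_\la,\IC_\kappa)\cong\bigoplus_\nu\Hom^\bullet_{G'}(\iota_\nu^*\IC_\la,\iota_\nu^!\IC_\kappa),$$
where $\iota_\nu$ is the inclusion of $X_\nu$. Both restrictions are sums of shifted constant sheaves. So the summand for $\nu$ has Poincar\'e series $d_{\nu\la}d_{\nu\kappa}g_\nu$.
\end{proof}

The polynomials $d_{\nu\la}$ can be computed from the Schubert cells in the fibres of the $\pi_\la$, by the usual recursion based on the decomposition theorem.

\begin{example}
Take $\fg=\osp(3|2)$, so that $G'=SL_2$. The closure of $X_{\{p\}}$ is the variety of $2\times p$ matrices of rank at most one. It is a plane if $p=1$. For $p\ge2$ its only singularity is the origin, and $\pi_{\{p\}}$ is small with exceptional fibre $\mathbb P^1$. Hence
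$$d_{\emptyset,\{1\}}=q^2,\qquad d_{\emptyset,\{p\}}=q^{p-1}+q^{p+1}\ \ (p\ge2),\qquad d_{\{p'\},\{p\}}=q^{p-p'}\ \ (p'\le p).$$
For $p,p'\ge2$, Corollary~\ref{CorYon} gives
$$\sum_i\dim\Ext^i_{\cF}(L(\{p\}),L(\{p'\}))\,q^i=\frac{q^{|p-p'|}+q^{p+p'-2}}{1-q^2}.$$
In degree one we recover the quiver of type $D_\infty$ found in \cite{Ge}. Its two short branches are the trivial and the natural module, which correspond to the origin and the plane.
\end{example}

\begin{question}
Our construction uses that the dual partner $K$ of $\fg$ is an ordinary reductive group. The queer and periplectic Lie superalgebras have only supergroups as dual partners. Is there an analogue of Theorem~\ref{ThmLoc} for them? For $\mathfrak{pe}(2)$ this is the rank one case of the Takiff extension in \cite{CC}.
\end{question}

\end{document}
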